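\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bA}{\mathbb A}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\g}{\mathfrak g}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\sL}{\mathscr L}
\newcommand{\sD}{\mathscr D}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Subconvex bounds for Gross--Prasad periods]{Subconvex bounds for Gross--Prasad periods of automorphic forms on orthogonal groups}
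\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove subconvex bounds in the spectral aspect for the Gross--Prasad periods of $\SO(n+1)\times\SO(n)$, for every $n\geq3$, when the smaller group is anisotropic and both representations vary without conductor dropping. This is the orthogonal counterpart of a theorem of Nelson for unitary groups. The exponent of the saving, measured in the conductor, is of order $n^{-3}$, and no bound towards the Ramanujan conjecture is used. Subconvexity for the central $L$-value follows whenever the Ichino--Ikeda formula holds.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper, we prove a power saving over the convexity bound for the periods that Gross--Prasad \cite{GP} attached to automorphic representations $\pi$ of $\SO(n+1)$ and $\sigma$ of $\SO(n)$. For $n=2$ and $n=3$ these are toric and trilinear periods, for which subconvex bounds were obtained by Venkatesh \cite{Ve}, Michel--Venkatesh \cite{MV} and Bernstein--Reznikov \cite{BR}, among others. In arbitrary rank, Nelson--Venkatesh \cite{NV} evaluated the average over $\sigma$ for fixed $\pi$. For the unitary pairs $\mathrm U(n+1)\times\mathrm U(n)$, subconvexity was proved by Nelson \cite{Ne} in the spectral aspect, by Marshall \cite{Ma} in the depth aspect, and by Hu--Nelson \cite{HN} in horizontal aspects. The transversality argument of \cite{Ne} uses the one-dimensional centre of $\mathrm U(n)$. The centre of $\SO(n)$ is finite for $n\geq 3$, and as far as we know the orthogonal case has remained open in higher rank.

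We work over a number field, assume that $\SO(n)$ is anisotropic, and let the infinitesimal characters of $\pi$ and $\sigma$ at one real place grow at a common rate $T$. Put
\[
d:=\lfloor n^2/4\rfloor,\qquad \delta:=10^{-6}/n .
\]
Our first result, Theorem \ref{thm:A}, says that a Hecke eigenfunction of frequency $T$ has only a proportion $O(T^{-\delta})$ of its mass in a given spectral window of the subgroup. Our second result, Theorem \ref{thm:B}, bounds the normalized square of the period by
\[
\cL(\pi,\sigma)\ll T^{d-\delta}
\]
when the conductor does not drop, under local hypotheses of the same kind as in \cite{Ne}. The conductor has size $T^{4d}$, so the convexity bound is $T^d$. In terms of the conductor we save an exponent $10^{-6}n^{-3}$, whereas the exponent in \cite{Ne} is of order $n^{-5}$. Neither theorem depends on a conjecture. The passage to $L(\frac12,\pi\times\sigma)$ in Corollary \ref{cor:L} does: it needs the formula of Ichino--Ikeda \cite{II}, which was proved in low rank cases in \cite{Ic,GI} and which we do not prove here.

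We use amplification in the sense of Iwaniec--Sarnak \cite{IS}. As in \cite{Ne,Ma}, one must show that a vector of type $\sigma$ is almost orthogonal to its translates by elements away from the subgroup. Our substitute for the centre of $\mathrm U(n)$ is the family of Hamiltonian flows of the Casimir operators of $\SO(n)$. The required transversality comes from an identity among at most four Poisson brackets, the same in every rank, which we exploit in the manner of Kohn's multiplier ideals \cite{Ko}. The elements of the subgroup itself are handled in \cite{Ne} by a bound towards temperedness for $\sigma$. We replace this by an elementary inequality for Kneser's neighbour operator. It is related to the Hecke recurrence of Lindenstrauss \cite{Li} and to the non-concentration estimates of Shem-Tov--Silberman \cite{SS}.

Section \ref{sec:2} presents the case of a sum of squares in classical terms. Section \ref{sec:3} contains the archimedean analysis and Section \ref{sec:4} the arithmetic. The main theorems are proved in Section \ref{sec:5}, and Section \ref{sec:6} gives examples. We always assume $n\geq3$ and $T\geq1$, and write
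\[
\hbar:=1/T,\qquad r:=\lfloor (n+1)/2\rfloor,\qquad r':=\lfloor n/2\rfloor ,
\]
so that $d=rr'$ is the number of positive roots of $\SO(n+1)$. We fix a constant $C_0\geq1$. Implied constants may depend on $C_0$, on the quadratic spaces, and on fixed compact sets and finite sets of places.

\section{Hecke eigenvectors and branching for $\SO(n+1)$}\label{sec:2}

This section illustrates the results and is not used later. Let $E_\lambda$ be the irreducible representation of the compact group $\SO(n+1)$ with highest weight $\lambda\in\Z^r$. A modular form of weight $\lambda$ is a function $f$ from the genus of $\Z^{n+1}$ to $E_\lambda$ such that $f(\gamma\Lambda)=\gamma f(\Lambda)$ for $\gamma\in\SO(n+1,\Q)$. Put $\|f\|:=\max_\Lambda\|f(\Lambda)\|$. We call $f$ a Hecke eigenform if, for every odd prime $p$, it is an eigenfunction of summation over $p$-neighbours.

The restriction of $E_\lambda$ to $\SO(n)$ is multiplicity free. Let $\mathrm{pr}_\mu$ be the projection onto the constituent with highest weight $\mu\in\Z^{r'}$. The Gross--Prasad periods of $f$ are finite sums of inner products against the vectors $\mathrm{pr}_\mu f(\Lambda'\oplus\Z)$, and the convexity bound corresponds to the inequality $\|\mathrm{pr}_\mu\|\leq 1$.

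\begin{thm}
If $f$ is a Hecke eigenform of weight $\lambda$ and $T/C_0\leq|\lambda_i\pm\mu_j|\leq C_0T$ for all $i,j$, then
\[
\|\mathrm{pr}_\mu f(\Z^{n+1})\|^2\ll T^{-\delta}\|f\|^2 .
\]
\end{thm}

This follows from Theorem \ref{thm:A}, applied to $\phi(g)=\ip{g_\infty x,f(g_{\mathrm{fin}}\Z^{n+1})}$ with a unit vector $x\in E_\lambda$, together with the Schur orthogonality relations.

\section{Almost orthogonality of Casimir eigenfunctions}\label{sec:3}

In this section, $V$ is a non-degenerate real quadratic space of dimension $n+1$ and any signature, and $e\in V$ satisfies $\ip{e,e}=1$. Put $W:=e^\perp$, $G:=\SO(V)$ and $H:=\SO(W)$. We identify the Lie algebra $\g$ of $G$ with its dual by $\frac12\tr(\xi X)$.

\subsection{Invariants and their brackets}
Write $\xi\in\g$ in the form
\[
\xi e=b,\qquad \xi y=Ay-\ip{b,y}e\quad(y\in W),
\]
with $b\in W$ and $A\in\mathfrak{so}(W)$. Let $\chi_\xi(z)$ and $\chi_A(z)$ be the characteristic polynomials of $\xi$ and $A$, divided by $z$ if the degree is odd. They are even and monic, of degrees $2r$ and $2r'$. For $x\in V$ consider the formal series
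\[
m_x(z):=\ip{(z-\xi)^{-1}x,x}=\sum_{k\geq0}\ip{\xi^{2k}x,x}z^{-2k-1}.
\]
By Cramer's rule,
\begin{equation}\label{eq:cramer}
m_e(z)=\det(z-A)/\det(z-\xi).
\end{equation}

We compare $e$ with a second unit vector $e'=ce+w$, where $w\in W$. Let $\mathcal A$ be the ring of real polynomials in $(\xi,c,w)$ modulo the relation $c^2+\ip{w,w}=1$, and put
\[
s_j:=\ip{b,A^jw},\qquad B_k:=\ip{\xi^{2k}e',e'}-\ip{\xi^{2k}e,e}.
\]
Let $\mathcal I\subset\mathcal A$ be the ideal generated by all $s_k$ and $B_k$ with $k\geq1$. Since $\mathcal A$ is Noetherian, we may fix $J\geq n$ such that those with $1\leq k\leq J$ already generate $\mathcal I$.

\begin{lem}\label{lem:div}
The remainder of $\chi_A(z)^2\big((1-c^2)z^2+s_0^2\big)$ on division by $\chi_\xi(z)$ has all its coefficients in $\mathcal I$.
\end{lem}

\begin{proof}
Put $\mathcal R:=(z-A)^{-1}$. The equation $(z-\xi)(y+te)=w+ce$ is equivalent to
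\[
y=\mathcal R(w+tb),\qquad t\,(z+\ip{b,\mathcal Rb})=c-\ip{b,\mathcal Rw}.
\]
Hence $m_e=(z+\ip{b,\mathcal Rb})^{-1}$ and
\[
m_{e'}=\ip{\mathcal Rw,w}+m_e\,\big(c-\ip{b,\mathcal Rw}\big)\big(c+\ip{\mathcal Rb,w}\big).
\]
Modulo $\mathcal I$ we have $m_{e'}\equiv m_e$ and $\ip{b,\mathcal Rw}\equiv\ip{\mathcal Rb,w}\equiv s_0/z$. Therefore
\[
z^2\ip{\mathcal Rw,w}\equiv m_e\,\big((1-c^2)z^2+s_0^2\big).
\]
By \eqref{eq:cramer}, the polynomial $Y(z):=\det(z-A)\ip{\mathcal Rw,w}$ satisfies
\[
z^2\det(z-\xi)\,Y(z)\equiv\det(z-A)^2\big((1-c^2)z^2+s_0^2\big).
\]
For even $n$ this is the assertion. For odd $n$ we have $\det(z-A)=z\chi_A(z)$, and the assertion follows on cancelling $z^2$.
\end{proof}

For odd $k$, let $D_k$ be the derivation of $\mathcal A$ which annihilates $A$, $c$, $w$ and satisfies $D_kb=-A^kb$. It is differentiation along the vector field $\xi\mapsto[\xi,A^k]$. Thus it is a non-zero constant multiple of the Lie--Poisson bracket with $\tr A^{k+1}$.

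\begin{lem}\label{lem:br}
Put $\beta:=-B_1/2$ and $\alpha:=(D_1^3-D_3)\beta$. Then $D_ks_j=s_{j+k}$, and
\[
3s_2^3=s_2\,D_1\alpha-s_3\,\alpha,\qquad s_1^2=D_1^2\beta-cs_3-s_0s_2 .
\]
\end{lem}

\begin{proof}
Since $A^k$ is skew, $D_ks_j=s_{j+k}$ and $D_k\ip{b,b}=0$. From $\xi e'=cb+Aw-s_0e$ we get
\[
\beta=cs_1+\tfrac12s_0^2+\tfrac12\big(\ip{Aw,Aw}-(1-c^2)\ip{b,b}\big),
\]
and the last term is annihilated by every $D_k$. Consequently
\[
D_1^2\beta=cs_3+s_0s_2+s_1^2,\qquad D_1^3\beta=cs_4+s_0s_3+3s_1s_2,\qquad D_3\beta=cs_4+s_0s_3 .
\]
So $\alpha=3s_1s_2$ and $D_1\alpha=3s_2^2+3s_1s_3$, which gives the identities.
\end{proof}

\subsection{Wave packets}
On $\R^m$, write $D=-i\partial$ and $\|u\|_N:=\sum_{|\rho|\leq N}\|(\hbar D)^\rho u\|$. The transform
\[
\cT u(x,\zeta):=(2\pi\hbar)^{-m/2}(\pi\hbar)^{-m/4}\int e^{i(x-y)\cdot\zeta/\hbar}\,e^{-|x-y|^2/2\hbar}\,u(y)\,dy
\]
is an isometry from $L^2(\R^m)$ into $L^2(\R^{2m})$. We need the following form of its standard properties, compare \cite{CF,Ta}.

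\begin{lem}\label{lem:wp}
Let $P=\sum_{|\rho|\leq N}(\hbar D)^\rho(a_\rho+\hbar a_\rho')$, where the coefficients lie in a bounded subset of $C_c^\infty(\R^m)$ and the symbol $p=\sum a_\rho(x)\zeta^\rho$ is real. Put $H_p:=\partial_\zeta p\cdot\partial_x-\partial_xp\cdot\partial_\zeta$. If $u\in C_c^\infty(\R^m)$ satisfies $\|u\|_N\ll1$ and $\|Pu\|\ll\hbar$, then
\[
\||\zeta|^N\cT u\|\ll1,\qquad \|p\,\cT u\|\ll\hbar^{1/2},\qquad \big\|H_p|\cT u|^2\big\|_{L^1}\ll1 .
\]
\end{lem}

\begin{proof}
Replace the Gaussian in the definition of $\cT$ by a window whose derivatives $(\hbar\partial_y)^\rho$ are all $O(e^{-|x-y|^2/4\hbar})$. Integration by parts and Plancherel's theorem in $\zeta$ show that the resulting transform $\cT'$ satisfies $\|\zeta^\rho\cT'u\|\ll\|u\|_N$ for $|\rho|\leq N$. This gives the first bound.

Up to an error $O(\hbar)$ in $L^2$, the function $\cT Pu$ is the transform of $u$ with window
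\[
\sum_\rho a_\rho(y)(\zeta+\hbar D_x)^\rho e^{-|x-y|^2/2\hbar}.
\]
We expand this to first order in $y-x$ and $\hbar D_x$. Each of these contributes a factor $\hbar^{1/2}$ when applied to the Gaussian, so the estimate for $\cT'$ yields
\[
\cT Pu=p\,\cT u+\big(\partial_\zeta p\cdot(\hbar D_x-\zeta)-\partial_xp\cdot\hbar D_\zeta\big)\cT u+O_{L^2}(\hbar),
\]
and the middle term is $O_{L^2}(\hbar^{1/2})$. This gives the second bound. Finally, multiply by $\overline{\cT u}$ and take imaginary parts. The two explicit terms on the right give $-\frac\hbar2H_p|\cT u|^2$, and everything else is $O(\hbar)$ in $L^1$.
\end{proof}

\subsection{Decay away from the subgroup}
For $(\lambda,\mu)\in\C^r\times\C^{r'}$ put
\[
\chi_\lambda(z):=\prod_i(z^2+\hbar^2\lambda_i^2),\qquad \chi_\mu(z):=\prod_j(z^2+\hbar^2\mu_j^2).
\]
We call $(\lambda,\mu)$ \emph{$T$-separated} if the following hold:
\begin{itemize}
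\item[(S1)] $\chi_\lambda$ and $\chi_\mu$ have real coefficients;
\item[(S2)] $|\lambda_i|\leq C_0T$ and $|\mu_j|\leq C_0T$ for all $i,j$;
\item[(S3)] for two indices $i$, say $i=1,2$, one has $|\lambda_i\pm\mu_j|\geq T/C_0$ for all $j$.
\end{itemize}
Infinitesimal characters of unitary representations always satisfy (S1). Given such a pair, let $\mathcal F$ be the set of real polynomials
\[
\tr\xi^{2k}-2\sum_i(-\hbar^2\lambda_i^2)^k,\qquad \tr A^{2k}-2\sum_j(-\hbar^2\mu_j^2)^k\qquad(1\leq k\leq J).
\]

For $X\in\g$ put $\partial_Xu(g):=\frac{d}{dt}u(e^{tX}g)|_{t=0}$. If $p$ is a polynomial on $\g^*$, let $p^\hbar$ be the operator obtained by substituting $-i\hbar\partial_X$ for $X$ and symmetrizing. Its principal symbol is $p(\xi)$, where $\xi\colon T^*G\to\g^*$ is the moment map of left translation. With $X_1,\dots,X_j$ running through a basis of $\g$, define
\[
\|u\|_*:=\sum_{j\leq N}\sum_{X_1,\dots,X_j}\hbar^j\|\partial_{X_1}\cdots\partial_{X_j}u\|+\hbar^{-1}\sum_{p\in\mathcal F}\|p^\hbar u\| .
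\]

\begin{proposition}\label{prop:decay}
There is an $N$, depending only on $n$, with the following property. Let $U\subset G$ be compact and let $(\lambda,\mu)$ be $T$-separated. For smooth $u,u'$ supported in $U$, and $\gamma\in G$ with $c:=\ip{\gamma e,e}\neq\pm1$, one has
\[
\Big|\int_Gu(g)\overline{u'(\gamma g)}\,dg\Big|\ll T^{-1/16384}\,|1-c^2|^{-1/2}\,\|u\|_*\|u'\|_* .
\]
\end{proposition}

\begin{proof}
We may suppose that $\|u\|_*=\|u'\|_*=1$ and $\gamma\in UU^{-1}$. Take $e':=\gamma^{-1}e$, so that $c$ and $w$ are bounded. Put $R:=\hbar^{-\tau}$, where $\tau>0$ will be chosen in terms of $n$, and let $N\geq\max(2J,1/\tau)$. We write $a\lessapprox a'$ if $a\ll R^Ca'$ for an exponent $C$ depending only on $n$, and we put $\eps_i:=\hbar^{3^{-i}}$.

Multiplication by a fixed smooth function is bounded for $\|\cdot\|_*$. By a partition of unity, it therefore suffices to estimate an inner product $\ip{u,u''}$ of functions supported in a fixed compact subset of a chart, where
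\[
\|u\|_N+\|u''\|_N\ll1,\qquad \|p^\hbar u\|+\|(p\circ\mathrm{Ad}\,\gamma)^\hbar u''\|\ll\hbar\quad(p\in\mathcal F).
\]
Let $U_1$ be a compact neighbourhood of the supports within the chart. We cut the operators off outside a larger neighbourhood $U_2$, so that Lemma \ref{lem:wp} applies. Outside $\mathcal B:=U_1\times\{|\zeta|\leq R\}$, the $L^2$-norm of $\cT u$ is $O(\hbar)$. Put
\[
Z:=\big\{(x,\zeta)\in\mathcal B:\ |p(\xi)|\leq\eps_1\text{ and }|p(\gamma\xi\gamma^{-1})|\leq\eps_1\text{ for all }p\in\mathcal F\big\}
\]
and $\nu:=|\cT u|^2\,dx\,d\zeta$. The second bound of Lemma \ref{lem:wp} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:Z}
|\ip{u,u''}|\leq\int|\cT u|\,|\cT u''|\ll\nu(Z)^{1/2}+\hbar^{1/6}.
\end{equation}
On $Z$, Newton's identities show that the coefficients of $\chi_\xi-\chi_\lambda$ and $\chi_A-\chi_\mu$ are $O(\eps_1)$. The same is true with $\gamma\xi\gamma^{-1}$ in place of $\xi$. By \eqref{eq:cramer}, we obtain $B_k\ll\eps_1$ on $Z$ for $k\leq J$.

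Call $f\in\mathcal A$ \emph{$i$-small} if $|f|\lessapprox\eps_i$ on $Z$ outside a set of $\nu$-measure $\lessapprox\eps_i$. We claim that for odd $k<2J$,
\begin{equation}\label{eq:step}
f\text{ is $i$-small}\quad\Longrightarrow\quad D_kf\text{ is $(i+1)$-small}.
\end{equation}
Let $\theta\geq0$ be a cutoff with bounded derivatives, equal to $1$ on $\mathcal B$ and supported in $U_2\times\{|\zeta|\leq2R\}$. For $\eps>0$ put
\[
a:=\eps\,\theta\,\arctan(f/\eps)\,D_kf .
\]
Let $p\in\mathcal F$ be the element containing $\tr A^{k+1}$. On polynomials in $\xi$ we have $H_p=c_kD_k$ with a constant $c_k\neq0$. Hence
\[
|a|\lessapprox\eps,\qquad \Big|H_pa-c_k\frac{\theta\,(D_kf)^2}{1+f^2/\eps^2}\Big|\lessapprox\eps .
\]
Since $H_p$ is divergence free, the third bound of Lemma \ref{lem:wp} gives $\int H_pa\,d\nu\ll\sup|a|$. It follows that
\[
\nu\big(\mathcal B\cap\{|f|\leq\eps,\ |D_kf|\geq\eps^{1/3}\}\big)\lessapprox\eps^{1/3},
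\]
which proves \eqref{eq:step}.

We now use Lemma \ref{lem:br}. As $\beta$ is $1$-small, the elements $D_1^2\beta$, $\alpha$ and $D_1\alpha$ are $5$-small. So $s_2^3$ is $5$-small, and $s_2$ is $6$-small. Then $s_{2+k}=D_ks_2$ is $7$-small and $s_{3+k}=D_1D_ks_2$ is $8$-small for all odd $k<2J$. Finally $s_1^2$ is $7$-small, so $s_1$ is $8$-small. Thus all the chosen generators of $\mathcal I$ are $8$-small.

Consequently, either $\nu(Z)\lessapprox\eps_8$, or there is a point of $Z$ at which all these generators are $\lessapprox\eps_8$ in absolute value. At such a point put $\ell(z):=(1-c^2)z^2+s_0^2$. By Lemma \ref{lem:div}, the remainder of $\chi_\mu^2\ell$ modulo $\chi_\lambda$ has coefficients $\lessapprox\eps_8$. So does its remainder modulo the factor
\[
\chi_0(z):=(z^2+\hbar^2\lambda_1^2)(z^2+\hbar^2\lambda_2^2).
\]
In the monomial basis of $\C[z]/(\chi_0)$, multiplication by $\chi_\mu^2$ has bounded entries by (S2). Its determinant is $\prod_{i\leq2}\prod_j\big(\hbar^2(\mu_j^2-\lambda_i^2)\big)^4$, which is bounded away from zero by (S3). As $\deg\ell<4$, we conclude that $|1-c^2|\lessapprox\eps_8$.

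Since $\nu(Z)$ and $c$ are bounded, in both cases $\nu(Z)\lessapprox\eps_8/|1-c^2|$. Now $\eps_8^{1/2}=\hbar^{1/13122}$, so the proposition follows from \eqref{eq:Z} once $\tau$ is small enough.
\end{proof}

\section{Kneser neighbours and the propagation of mass}\label{sec:4}

\subsection{Preliminaries}
From now on, $V$ is a non-degenerate quadratic space of dimension $n+1$ over a number field $F$, and $W=e^\perp$ is an \emph{anisotropic} hyperplane. We scale the form so that $\ip{e,e}=1$. Put $\bG:=\SO(V)$ and $\bH:=\SO(W)$, and write $[\bG]$ and $[\bH]$ for their adelic quotients. The second one is compact.

Fix a finite set $S$ of places containing the archimedean and dyadic ones, and let $G_S$, $H_S$, $V_S$ denote the products over $S$. We take $S$ so large that $e$ lies in a unimodular $\cO_S$-lattice $\Lambda_0\subset V$, and that
\[
\bH(\bA)=\bH(F)\,H_S\,(K^S\cap\bH(\bA)),
\]
where $K^S\subset\bG(\bA^S)$ is the stabilizer of $\Lambda_0$. At an odd place, all unimodular lattices in a quadratic space are conjugate under the special orthogonal group. Hence $\bG(\bA)/K^S=G_S\times\sL$, where $\sL$ is the set of unimodular $\cO_S$-lattices in $V$. Moreover, $\bH(F)$ is transitive on the set $\sL_0$ of those which contain $e$, and the stabilizer $\Gamma_H$ of $\Lambda_0$ in $\bH(F)$ is a cocompact lattice in $H_S$. We give $\sL$ the counting measure, and put
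\[
\mathcal X:=\bH(F)\backslash(G_S\times\sL).
\]

Let $v\notin S$ have uniformizer $\varpi$ and residue field $\mathbb F_q$. Two lattices in $\sL$ are \emph{$v$-neighbours} if they agree away from $v$ and their intersection has index $q$ in both. When discussing them we pass to completions at $v$. By Kneser's construction \cite{Kn}, the neighbours $\Lambda'$ of $\Lambda$ correspond bijectively to the isotropic lines in $\Lambda/\varpi\Lambda$, the line being the image of $\varpi\Lambda'$. If it is spanned by a vector $x\in\Lambda$ with $\ip{x,x}\in\varpi^2\cO_v$, the neighbour is
\[
\Lambda[x]:=\cO_v\varpi^{-1}x+\{y\in\Lambda:\ip{x,y}\in\varpi\cO_v\}.
\]
In particular, a vector of $\Lambda$ lies in $\Lambda[x]$ exactly when it is orthogonal to $x$ modulo $\varpi$. Summation over $v$-neighbours defines a symmetric Hecke operator $\cK_v$.

\subsection{Propagation of mass}
The \emph{depth} of $\Lambda$ at $v$ is the least $j\geq0$ with $\varpi^je\in\Lambda$. This stratification also underlies the theory of Shintani functions \cite{MS}. The depths of two neighbours differ by at most one. A lattice of depth $j\geq1$ has exactly one neighbour of depth $j-1$, namely $\Lambda[\varpi^je]$, which we call its \emph{parent}.

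If $\Lambda=\cO_ve\oplus M$ has depth zero, its neighbours of depth zero are the $\Lambda[\ell]$ for the isotropic lines $\ell$ in $\bar M:=M/\varpi M$. Its children are the lattices $\Lambda_u$ attached to the lines through $e+u$, where $u\in\bar M$ and $\ip{u,u}=-1$. The usual point counts for quadrics show, with absolute constants, that there are $O(q^{n-2})$ neighbours of the first kind and $k_v\asymp q^{n-1}$ of the second. Every lattice therefore has $O(q^{n-1})$ neighbours.

\begin{lem}\label{lem:nb}
The parents of the depth one neighbours of $\Lambda_u$ are the lattices $\Lambda[\ell]$ with $\ell\subset\bar M$ isotropic and orthogonal to $u$. Each of them occurs $q$ times.
\end{lem}

\begin{proof}
Lift $u$ to $M$ with $\ip{u,u}=-1$. Put $x:=e+u$, $y:=(e-u)/2$ and $M':=M\cap u^\perp$. Then
\[
\Lambda=\cO_vx\oplus\cO_vy\oplus M',\qquad \Lambda_u=\cO_v\varpi^{-1}x\oplus\cO_v\varpi y\oplus M',
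\]
and $\varpi e\equiv\varpi y$ modulo $\varpi\Lambda_u$. So a neighbour of $\Lambda_u$ has depth one exactly when its line is orthogonal to, and different from, the line of $\varpi y$. These lines are spanned by the vectors $z=m+t\varpi y$. Here $t$ runs through $\cO_v/\varpi$, and $m\in M'$ runs through isotropic representatives of the isotropic lines in $M'/\varpi M'$.

Both $\Lambda_u[z]$ and $\Lambda[z]=\Lambda[m]$ contain
\[
\cO_v\varpi^{-1}z+\{a\in\Lambda\cap\Lambda_u:\ip{a,z}\in\varpi\cO_v\}.
\]
This lattice has the same volume as $\Lambda\cap\Lambda_u$, and so has index $q$ in each of them. As $\Lambda[m]$ has depth zero, it is the parent of $\Lambda_u[z]$.
\end{proof}

Let $\sL_{v,j}$ be the set of lattices of depth $j$ at $v$ and depth zero at all other places outside $S$. Let $\mathcal X_{v,j}$ be the corresponding part of $\mathcal X$.

\begin{proposition}\label{prop:mass}
Let $\Psi$ be a function on $\mathcal X$ with $\cK_v\Psi=t\Psi$ for some $t\in\R$. Suppose that its restrictions $\Psi_j$ to $\mathcal X_{v,j}$ are square integrable for $j=0,1,2$. Then, with an absolute implied constant,
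\[
\|\Psi_0\|^2\ll\|\Psi_1\|^2+\|\Psi_2\|^2 .
\]
\end{proposition}

\begin{proof}
Let $\cK_{ij}\colon L^2(\mathcal X_{v,j})\to L^2(\mathcal X_{v,i})$ be the blocks of $\cK_v$. The operators $\iota:=\cK_{10}$ and $\cK_{21}$ are pull-backs along the parent map. Hence $\iota^*\iota=k_v$ and $\|\cK_{12}\|^2\ll q^{n-1}$. We claim that $\mathcal E:=\cK_{11}\iota-\iota\cK_{00}$ satisfies
\begin{equation}\label{eq:E}
\|\mathcal E\|\ll q^{n-1}.
\end{equation}
Suppress the variable in $G_S$, and let $\omega$ be a non-trivial additive character of $\mathbb F_q$. By Lemma \ref{lem:nb},
\[
(\mathcal Ef)(\Lambda_u)=\sum_\ell(q\mathbf 1_{\ell\perp u}-1)f(\Lambda[\ell])=\sum_\ell f(\Lambda[\ell])\sum_{0\neq z\in\ell}\omega(\ip{z,u}),
\]
where $\ell$ runs through the isotropic lines in $\bar M$. The right side is defined for all $u\in\bar M$ and is invariant under scaling of $u$. Each line in $\bar M$ contains at most two vectors with $\ip{u,u}=-1$. Parseval's identity on $\bar M$ therefore gives
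\[
\sum_{\ip{u,u}=-1}|(\mathcal Ef)(\Lambda_u)|^2\leq\frac2{q-1}\cdot q^n(q-1)\sum_\ell|f(\Lambda[\ell])|^2 .
\]
Integrating over $\mathcal X_{v,0}$, we get $\|\mathcal Ef\|^2\ll q^nq^{n-2}\|f\|^2$, which is \eqref{eq:E}.

In depths zero and one, the eigenvalue equation reads
\[
t\Psi_0=\cK_{00}\Psi_0+\iota^*\Psi_1,\qquad t\Psi_1=\iota\Psi_0+\cK_{11}\Psi_1+\cK_{12}\Psi_2 .
\]
Pair the second equation with $\iota\Psi_0$, and use the first in the form
\[
\cK_{11}\iota\Psi_0=t\,\iota\Psi_0-\iota\iota^*\Psi_1+\mathcal E\Psi_0 .
\]
The terms containing $t$ cancel, and we are left with
\[
k_v\|\Psi_0\|^2=\|\iota^*\Psi_1\|^2-\ip{\Psi_1,\mathcal E\Psi_0}-\ip{\cK_{12}\Psi_2,\iota\Psi_0}.
\]
Division by $k_v$ gives $\|\Psi_0\|^2\leq\|\Psi_1\|^2+O\big(\|\Psi_0\|(\|\Psi_1\|+\|\Psi_2\|)\big)$, and the assertion follows.
\end{proof}

\subsection{Counting rational elements}
For $Q\geq1$, let $\mathcal P$ be the set of places $v\notin S$ with $q\leq Q$, and put
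\[
\sL^*:=\sL_0\sqcup\bigsqcup_{v\in\mathcal P}(\sL_{v,1}\sqcup\sL_{v,2}).
\]
Passing to parents defines an $\bH(F)$-equivariant retraction $\sL^*\to\sL_0$. Its fibre $\sD$ over $\Lambda_0$ satisfies $|\sD|\ll Q^{2n-1}$.

\begin{lem}\label{lem:count}
Let $U\subset G_S$ be compact and $\Lambda',\Lambda''\in\sD$. There are $O(Q^{4n+4})$ elements $\gamma\in\bG(F)\cap U$ with $\gamma\Lambda'=\Lambda''$. For each of them, either $\gamma e=\pm e$, or $|1-\ip{\gamma e,e}^2|_v\gg Q^{-8}$ for all $v\in S$.
\end{lem}

\begin{proof}
There is an ideal $\mathfrak a'\subset\cO_S$ of norm at most $Q^2$ with $\mathfrak a'\Lambda_0\subset\Lambda'\subset\mathfrak a'^{-1}\Lambda_0$, and likewise an ideal $\mathfrak a''$ for $\Lambda''$. With $\mathfrak a:=\mathfrak a'\mathfrak a''$, the vector $\gamma^{-1}e$ lies in $\mathfrak a^{-1}\Lambda_0$ and in a fixed compact subset of $V_S$. As $\Lambda_0$ is discrete in $V_S$, this leaves $O(Q^{4(n+1)})$ possibilities for $\gamma^{-1}e$. If $\gamma_1^{-1}e=\gamma_2^{-1}e$, then $\gamma_1\gamma_2^{-1}\in\bH(F)$ fixes $\Lambda''$, and hence $\Lambda_0$. It thus lies in the finite set $\Gamma_H\cap UU^{-1}$. This proves the first assertion.

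Write $\gamma^{-1}e=ce+w$. If $w\neq0$, then $1-c^2=\ip{w,w}$ is a non-zero element of $\mathfrak a^{-2}$, because $W$ is anisotropic. It is bounded at every place of $S$, so the second assertion follows from the product formula.
\end{proof}

\section{Bounds for periods and central $L$-values}\label{sec:5}

\subsection{Non-concentration on the spectrum of the subgroup}
Fix a real place $v_0$ of $F$, and apply the notation of Section \ref{sec:3} to $G=\bG(F_{v_0})$ and $H=\bH(F_{v_0})$. Infinitesimal characters always refer to $v_0$. For a smooth function $\phi$ on $[\bG]$ put
\[
\|\phi\|_{N,T}:=\sum_{j\leq N}\sum_{X_1,\dots,X_j}T^{-j}\|X_1\cdots X_j\phi\|_{L^2([\bG])},
\]
where the basis elements $X_i$ of $\g$ act on the right. For $g\in\bG(\bA)$, let $\phi_g$ be the function $h\mapsto\phi(hg)$ on $[\bH]$.

Let $P_\mu$ be the orthogonal projection of $L^2([\bH])$ onto the sum of all automorphic representations whose infinitesimal character is within distance one of $\mu$, up to permutations and sign changes. The first main result improves on the trivial bound, in which $T^{-\delta}$ is replaced by $1$.

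\begin{thm}[\bf Spectral non-concentration]\label{thm:A}
Let $\Omega\subset G_S$ be compact, let $N$ be as in Proposition \ref{prop:decay}, and let $(\lambda,\mu)$ be $T$-separated. Let $\phi$ be a smooth $K^S$-invariant function on $[\bG]$ which has infinitesimal character $\lambda$ and is an eigenfunction of $\cK_v$ for all $v\notin S$. Then
\[
\int_\Omega\|P_\mu\phi_g\|^2_{L^2([\bH])}\,dg\ll T^{-\delta}\,\|\phi\|_{N,T}^2 .
\]
\end{thm}

\begin{proof}
We may suppose that $\|\phi\|_{N,T}=1$. The Hecke eigenvalues are then real. Put $Q:=T^{2^{-18}/n}$.

Since $P_\mu$ commutes with right translations, it acts continuously on $C^\infty([\bH])$, and $\Phi(g):=(P_\mu\phi_g)(1)$ is a smooth function on $\mathcal X$ with
\[
\Phi(hg)=(P_\mu\phi_g)(h)\qquad(h\in\bH(\bA)).
\]
The map $\phi\mapsto\Phi$ commutes with the right action of $\bG(\bA)$. So $\Phi$ has the same infinitesimal character and Hecke eigenvalues as $\phi$.

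Choose $\psi_0\in C_c^\infty(V_S)$ with values in $[0,1]$ and equal to $1$ on $\Omega^{-1}e$. Put $\psi(g):=\psi_0(g^{-1}e)$ for $g\in G_S$, and
\[
f:=\psi^2\,\mathbf 1_{\sL^*}\Phi,\qquad \mathcal M:=\int_{\mathcal X}\psi^2\,\mathbf 1_{\sL^*}|\Phi|^2 .
\]
Proposition \ref{prop:mass} applies to $\Psi=\psi\Phi$ for every $v\in\mathcal P$. Summing over $v$, we obtain
\begin{equation}\label{eq:lower}
\mathcal M\gg(1+|\mathcal P|)\int_{\mathcal X}\psi^2\,\mathbf 1_{\sL_0}|\Phi|^2\gg(1+|\mathcal P|)\int_\Omega\|P_\mu\phi_g\|^2\,dg .
\end{equation}
By the prime ideal theorem, $1+|\mathcal P|\gg T^\delta$. It therefore suffices to prove that $\mathcal M\ll1$.

Choose $\theta\in C_c^\infty(G_S)$ with $\sum_{\eta\in\Gamma_H}\theta(\eta g)=\psi(g)^2$, and define $f^\circ:=\theta\,\mathbf 1_{\sD}\Phi$ on $G_S\times\sL$. Then $f$ is the sum of the translates of $f^\circ$ by $\bH(F)$. Let $\Theta$ be the sum of its translates by $\bG(F)$, a compactly supported function on $[\bG]$. The cutoff $\psi^2\mathbf 1_{\sL^*}$ is left $\bH(\bA)$-invariant and $P_\mu$ is an orthogonal projection, so that
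\begin{equation}\label{eq:CS}
\mathcal M=\int_{\mathcal X}\phi\bar f=\int_{[\bG]}\phi\,\overline\Theta\leq\|\Theta\| .
\end{equation}
With $u_\Lambda:=f^\circ(\cdot,\Lambda)$, unfolding gives
\begin{equation}\label{eq:geom}
\|\Theta\|^2=\sum_{\Lambda',\Lambda''\in\sD}\ \sum_{\substack{\gamma\in\bG(F)\\ \gamma\Lambda'=\Lambda''}}\int_{G_S}u_{\Lambda'}(g)\overline{u_{\Lambda''}(\gamma g)}\,dg .
\end{equation}
The elements with $\gamma e=\pm e$ form two cosets $\gamma_0\bH(F)$ in the normalizer of $\bH(F)$. Each coset contributes $\ip{f,f(\gamma_0\,\cdot)}$, which has absolute value at most $\|f\|^2\leq\mathcal M$.

For the other terms we need an a priori bound. Let $U\subset G_S$ be compact, and let $\mathcal Y\subset\mathcal X$ be the image of $H_SU\times\sL^*$. The set $U\times\sD$ maps to $\mathcal Y$ with bounded multiplicity, and $U'\times\sD$ covers $\mathcal Y$ for some fixed compact $U'$. Since $\mathcal Y$ is the image of a union of $\bH(\bA)$-orbits and $P_\mu$ is a contraction, Lemma \ref{lem:count} yields
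\begin{equation}\label{eq:apriori}
\begin{split}
\sum_{\Lambda\in\sD}\int_U|\Phi(g,\Lambda)|^2dg&\ll\int_{\mathcal Y}|\Phi|^2\leq\int_{\mathcal Y}|\phi|^2\\
&\leq\sum_{\Lambda\in\sD}\int_{U'}|\phi(g,\Lambda)|^2dg\ll|\sD|\,Q^{4n+4}.
\end{split}
\end{equation}
The same argument applies to $\hbar^jX_1\cdots X_j\Phi$ for $j\leq N$, and on compact sets the right derivatives control the left ones.

Next let $p\in\mathcal F$. By the Harish-Chandra isomorphism, if $p$ is of the first kind, then $p^\hbar$ acts on $\Phi$ by a scalar which is $O(\hbar)$. If $p$ is of the second kind, then $p^\hbar$ acts along the $\bH(\bA)$-orbits through the centre of the enveloping algebra of $H$, and has norm $O(\hbar)$ on the range of $P_\mu$. Thus the bound \eqref{eq:apriori} also holds for $\hbar^{-1}p^\hbar\Phi$. The commutator $\hbar^{-1}[p^\hbar,\theta]$ is controlled by the derivatives already estimated. Writing $G_S=G\times G'$, we conclude that
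\[
\sum_{\Lambda\in\sD}\int_{G'}\|u_\Lambda(\cdot,g')\|_*^2\,dg'\ll|\sD|\,Q^{4n+4}.
\]

For the terms of \eqref{eq:geom} with $\gamma e\neq\pm e$, we apply Proposition \ref{prop:decay} in the variable $G$, and the Cauchy--Schwarz inequality in $G'$ and in $\sD$. By Lemma \ref{lem:count}, their sum is
\[
\ll Q^{4n+4}\cdot T^{-2^{-14}}Q^4\cdot|\sD|^2Q^{4n+4}\ll T^{-2^{-14}}Q^{12n+10}\leq1,
\]
because $12n+10\leq16n$. Together with \eqref{eq:CS} this gives $\mathcal M^2\leq2\mathcal M+O(1)$. Hence $\mathcal M\ll1$, and the theorem follows from \eqref{eq:lower}.
\end{proof}

\subsection{Normalized periods}
Let $\pi\subset L^2([\bG])$ and $\sigma\subset L^2([\bH])$ be irreducible automorphic representations which are unramified outside $S$ and tempered at the places of $S$. Temperedness at $S$ serves only to normalize the periods. For $v\in S$, the formula
\[
\cH_v(x,y):=\sum_u\int_{\bH(F_v)}\ip{\pi_v(h)x,y}\ip{u,\sigma_v(h)u}\,dh
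\]
defines a continuous non-negative Hermitian form on the smooth vectors of $\pi_v$ \cite[\S18]{NV}. Here $u$ runs through an orthonormal basis of $\sigma_v$ whose members are isotypic under a maximal compact subgroup.

We assume that no $\cH_v$ vanishes identically. By the multiplicity one theorems \cite{AGRS,Wa,SZ}, there is then a unique $\cL(\pi,\sigma)\geq0$ such that
\begin{equation}\label{eq:defL}
\|\mathrm{pr}_\sigma(\phi|_{[\bH]})\|^2=\cL(\pi,\sigma)\prod_{v\in S}\cH_v(\phi_v,\phi_v)
\end{equation}
for all smooth $\phi=\otimes_{v\in S}\phi_v\in\pi^{K^S}$, where $\mathrm{pr}_\sigma$ is the orthogonal projection onto $\sigma$. This is the quantity studied in \cite{NV,Ne}.

For $v\in S$ fix a compact neighbourhood $\Omega_v$ of the identity in $\bG(F_v)$, and put
\[
\overline{\cH}_v(x,y):=\int_{\Omega_v}\cH_v(gx,gy)\,dg,\qquad \kappa(\pi,\sigma):=\prod_{v\in S\setminus\{v_0\}}\ \sup_{\|x\|=1}\overline{\cH}_v(x,x).
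\]
The number $\kappa(\pi,\sigma)$ is positive and depends only on the components at $S\setminus\{v_0\}$. At a finite place, its factor is at least $\mathrm{vol}(K')\cH_v(x,x)$ for any unit vector $x$ fixed by an open subgroup $K'\subset\Omega_v$. The factor is thus bounded below in families that have test vectors of bounded level.

If $\bG(F_v)$ is compact, we take $\Omega_v=\bG(F_v)$ and use probability measures. Then $\cH_v$ has trace one, and Schur's lemma gives
\begin{equation}\label{eq:schur}
\overline{\cH}_v(x,x)=\|x\|^2/\dim\pi_v .
\end{equation}

Let $\lambda$ and $\mu$ be the infinitesimal characters of $\pi$ and $\sigma$. At $v_0$ we impose the analogues of the conditions of \cite{Ne}:
\begin{itemize}
\item[(H1)] The conductor does not drop: $T/C_0\leq|\lambda_i\pm\mu_j|\leq C_0T$ for all $i,j$.
\item[(H2)] If $G$ is not compact, the pair is orbit-distinguished. This means that
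\[
\cO_{\pi,\sigma}:=\{\xi\in\cO_\pi: A\in\cO_\sigma\}\neq\emptyset,
\]
where $\cO_\pi$ and $\cO_\sigma$ are the unions of regular coadjoint orbits in the Kirillov character formulas of $\pi_{v_0}$ and $\sigma_{v_0}$.
\end{itemize}

For non-compact $G$ we use three results of Nelson--Venkatesh \cite[\S\S12, 14, 17, 19]{NV}. Call $\xi$ \emph{stable} if $\chi_\xi$ and $\chi_A$ have no common root. On $\pi_{v_0}$ put $\Delta:=1-\hbar^2\sum_iX_i^2$. For $a\in C_c^\infty(\g^*)$, let $\mathrm{Op}(a)$ be the integral of $\pi_{v_0}(\exp X)$ against the inverse Fourier transform of $a(\hbar\,\cdot)$, smoothly truncated near $X=0$.
\begin{itemize}
\item[(N1)] For a sufficiently large fixed $N'$, one has $\tr\Delta^{-N'}\ll T^d$.
\item[(N2)] The stable elements form an algebraic principal $H$-bundle over the corresponding pairs of infinitesimal characters. In particular, under (H1) and (H2) the set $\hbar\cO_{\pi,\sigma}$ is an $H$-torsor, and it meets a fixed compact set $\mathcal C$ of stable elements.
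\item[(N3)] Let $a$ be fixed and supported on stable elements, and let $(x_i)$ be an orthonormal eigenbasis of $\Delta$. Uniformly for $g\in\Omega_{v_0}$,
\[
\sum_i\cH_{v_0}(g\,\mathrm{Op}(a)x_i,\,gx_i)=\int_{\hbar\cO_{\pi,\sigma}}a(g^{-1}\xi g)\,d\xi+o(1)\qquad(T\to\infty),
\]
where $d\xi$ is the transport of the Haar measure of $H$.
\end{itemize}

Our second main result follows by a comparison of Hermitian forms, in the spirit of \cite{BR}.

\begin{thm}[\bf Subconvex bound for Gross--Prasad periods]\label{thm:B}
Under {\rm(H1)} and {\rm(H2)}, and for all sufficiently large $T$,
\[
\cL(\pi,\sigma)\ll\kappa(\pi,\sigma)^{-1}\,T^{d-\delta}.
\]
\end{thm}

\begin{proof}
By (H1), the pair $(\lambda,\mu)$ is $T$-separated. Apply Theorem \ref{thm:A} with $\Omega=\prod_v\Omega_v$, insert \eqref{eq:defL}, and take the supremum over the unit vectors $\phi_v$ with $v\neq v_0$. For every smooth $x\in\pi_{v_0}$, this gives
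\begin{equation}\label{eq:forms}
\kappa(\pi,\sigma)\,\cL(\pi,\sigma)\,\overline{\cH}_{v_0}(x,x)\ll T^{-\delta}\|x\|_{N,T}^2\ll T^{-\delta}\|\Delta^Nx\|^2 .
\end{equation}
If $G$ is compact, then $\|\Delta\|\ll1$, and $\dim\pi_{v_0}\ll T^d$ by Weyl's dimension formula. The theorem then follows from \eqref{eq:schur}.

Otherwise, fix $a\geq0$, supported on stable elements and equal to $1$ near $\mathcal C$. By (N2) and (N3), for large $T$ we have
\[
\Big|\sum_i\overline{\cH}_{v_0}(\mathrm{Op}(a)x_i,x_i)\Big|\gg1 .
\]
The Cauchy--Schwarz inequality for $\overline{\cH}_{v_0}$ and \eqref{eq:forms} now give
\begin{align*}
\kappa(\pi,\sigma)\,\cL(\pi,\sigma)&\ll T^{-\delta}\sum_i\|\Delta^N\mathrm{Op}(a)x_i\|\,\|\Delta^Nx_i\|\\
&\leq T^{-\delta}\,\|\Delta^N\mathrm{Op}(a)\Delta^{N+N'}\|\,\tr\Delta^{-N'}.
\end{align*}
The operator $\mathrm{Op}(a)$ is given by a function on $G$ whose left and right derivatives of total order $j$ have $L^1$-norm $O(\hbar^{-j})$. Hence the operator norm above is $O(1)$, and (N1) completes the proof.
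\end{proof}

For everywhere tempered $\pi$ and $\sigma$, the Ichino--Ikeda conjecture \cite{II} asserts that
\begin{equation}\label{eq:II}
\cL(\pi,\sigma)=\frac{c_S}{2^k}\,\frac{L^S(\frac12,\pi\times\sigma)}{L^S(1,\pi,\mathrm{Ad})\,L^S(1,\sigma,\mathrm{Ad})},
\end{equation}
where $c_S>0$ does not depend on the representations and $k$ is bounded in terms of $n$. Under (H1), the analytic conductor of $\pi\times\sigma$ at $v_0$ is comparable to
\[
C:=\prod_{i,j}|\lambda_i^2-\mu_j^2|^2\asymp T^{4d}.
\]
Since $4d\leq n^2$, Theorem \ref{thm:B} has the following consequence.

\begin{cor}[\bf Subconvexity for central values]\label{cor:L}
In the situation of Theorem \ref{thm:B}, suppose that \eqref{eq:II} holds for $(\pi,\sigma)$. Then
\[
\frac{L^S(\frac12,\pi\times\sigma)}{L^S(1,\pi,\mathrm{Ad})\,L^S(1,\sigma,\mathrm{Ad})}\ll\kappa(\pi,\sigma)^{-1}\,C^{\frac14-\frac1{10^6n^3}} .
\]
\end{cor}

\section{Examples}\label{sec:6}

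\subsection{Totally definite forms}
Let $F$ be totally real and $V$ totally definite. Then (H2) is void, and the proof of Theorem \ref{thm:B} does not use (N1)--(N3). Suppose that (H1) holds at every real place $v$ with some parameter $T_v$, and choose $v_0$ so that $T_{v_0}$ is maximal. By \eqref{eq:schur}, in any family in which the finite factors of $\kappa$ are bounded below we obtain
\[
\cL(\pi,\sigma)\ll\Big(\prod_{v\mid\infty}T_v\Big)^{d-\delta/[F:\Q]}.
\]
This bound is subconvex in all weights simultaneously, however different their sizes.

\subsection{Maass forms on split orthogonal groups}
Let $F=\Q(\sqrt2)$ and $n=2m$. Give $W$ the form
\[
x_1^2+\dots+x_m^2-\sqrt2\,(y_1^2+\dots+y_m^2).
\]
It is definite at one real place, and hence anisotropic. At the other place $v_0$ we have $G=\SO(m+1,m)$ and $H=\SO(m,m)$. Let $\pi_{v_0}$ and $\sigma_{v_0}$ be tempered spherical principal series with regular parameters $\lambda=i\lambda'$ and $\mu=i\mu'$.

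Condition (H2) is automatic here. Indeed, take $A\in\cO_\sigma$, diagonal with entries $\pm\mu_j'$ in a hyperbolic basis, and let $b_{\pm j}$ be the coordinates of $b$. By \eqref{eq:cramer} and the proof of Lemma \ref{lem:div},
\[
\frac{\chi_\xi(z)}{\chi_A(z)}=1+\sum_{j=1}^m\frac{2b_jb_{-j}}{z^2-\mu_j'^2}.
\]
By partial fractions, one can choose a real $b$ with $\chi_\xi(z)=\prod_i(z^2-\lambda_i'^2)$, and then $\xi\in\cO_{\pi,\sigma}$. Theorem \ref{thm:B} thus applies to all locally distinguished pairs of such Hecke--Maass forms, tempered at $S$, whose conductor does not drop.

\end{document}
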